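\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\wh}{\widehat}
\newcommand{\E}{\mathbb E}
\newcommand{\Ev}{\overline{\mathbb E}\,}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sV}{\mathsf V}
\newcommand{\edd}{\varepsilon_{\rm dd}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\QED}{\hfill$\Box$\medskip}

\title{The ground state energy of a dilute dipolar Bose gas:\\
the Lima--Pelster formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bosons on a three-dimensional torus with a fixed pair potential
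that equals the dipolar interaction $d(1-3\cos^2\vartheta)/|x|^3$ outside a
ball. The thermodynamic limit is taken at density $\varrho$. For $d$ small
compared with the radius of the ball, and for a sufficiently repulsive
bounded core, we prove that the ground state energy per particle is
$$
4\pi a\varrho\Big[1+\frac{128}{15\sqrt\pi}\,Q_5(\edd)(\varrho a^3)^{1/2}
+o(\varrho^{1/2})\Big],\qquad
Q_5(\varepsilon)=\int_0^1(1-\varepsilon+3\varepsilon t^2)^{5/2}dt ,
$$
as $\varrho\to0$. Here $a$ is the scattering length of the full potential
and $\edd=d/6a$. Every value $\edd\in[0,1)$ occurs in our class. This
confirms the prediction of Sch\"utzhold et al.\ and of Lima and Pelster.
\end{abstract}

\section{Introduction}

Condensates of magnetic atoms form self-bound droplets and supersolids
\cite{Rev}. The accepted explanation rests on the second order term in the
energy of a homogeneous dipolar gas, but this term has so far been computed
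only within Bogoliubov's approximation. Much more is known for short range
repulsion. There the leading term is due to Dyson \cite{D} and
Lieb--Yngvason \cite{LY}. The Lee--Huang--Yang correction \cite{LHY} was
proved as an upper bound in \cite{YY,BCS,BBCOS} and as a lower bound in
\cite{FS}. In this paper we prove both bounds for a dipolar gas.

Let the pair potential $V$ be equal to $d(1-3\cos^2\vartheta)/|x|^3$ at
large distances, where $\vartheta$ is the angle between $x$ and the
polarization axis. Let $a$ be its scattering length and put $\edd=d/6a$, in
units with $\hbar=2m=1$. The homogeneous gas is expected to be stable for
$\edd<1$. In this range Sch\"utzhold, Uhlmann, Xu and Fischer \cite{SUXF}
and Lima and Pelster \cite{LP} predicted the energy per particle
\begin{equation}\label{LP}
e(\varrho)=4\pi a\varrho\Big[1+\frac{128}{15\sqrt\pi}\,Q_5(\edd)
(\varrho a^3)^{1/2}+o(\varrho^{1/2})\Big].
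\end{equation}

The dipolar tail changes sign and is not integrable. Moreover it acts with
the same strength on every scale between the core and the healing length.
For potentials with a negative part of short range, the leading term was
obtained in \cite{Lee,Yin} and a higher order upper bound in \cite{BOSS}.
The usual assumptions of radial symmetry and finite range are examined in
\cite{RT}. For trapped dipoles with an $N$-dependent potential, Triay
\cite{T} derived the Gross--Pitaevskii functional. We are not aware of an
earlier proof of either inequality in \eqref{LP}.

We prove \eqref{LP} when $d$ is small compared with the core radius. Some
such condition is needed, because strong dipoles bind. The potential stays
fixed as $\varrho\to0$, the constant in \eqref{LP} is obtained exactly, and
$\edd$ may be arbitrarily close to $1$. The core may be arbitrarily high,
but we do not treat hard cores.

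Our trial state is related to the work of Erd\H os, Schlein and Yau \cite{ESY} on
states made of pairs with momenta $k,-k$. They complete a square around the
scattering solution. This turns the energy into a sum of one-variable
problems, which they minimize explicitly. Their second order constant is
too large by a factor $1+O(h)$, where $h=\wh V(0)/8\pi a-1$. We complete the
square around the scattering solution in the many-body energy itself. What
remains is a potential with $h\to0$, for which the analogous minimization is sharp.
Its minimizer defines our trial state, and also a second square that gives
the lower bound.

We write the pair state in density variables, as in \cite{BZ}. A product of
a Jastrow factor and a pair state was used in the thermodynamic limit in
\cite{BBCOS}. We analyze ours with the Georgii--Nguyen--Zessin identity
\cite{NZ}. The lower bound does not use condensation. It needs bounds of
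Ruelle type \cite{R} for the true ground state. Their proof combines
localization in Fock space \cite{Lew}, Neumann boxes \cite{LY}, a tree of
cubes as in \cite{LS}, and Agmon's weights \cite{A}.

\section{Setup}

Put $\Omega(x)=3x_3^2/|x|^2-1$ and $\Omega(0)=0$. The dipolar kernel is the
principal value $K=-\Omega/|x|^3$. With $\wh h(k)=\int e^{-ikx}h(x)dx$ we
have $\wh K=\frac{4\pi}3\Omega$. Fix $0\le\gamma<1$ and a radial function
$\zeta\in C_c^\infty(\{|x|<1\})$ with $\zeta\ge0$, $\wh\zeta\ge0$ and
$\int\zeta=1$. Our potentials are
\begin{equation}\label{V}
V=V_0+v,\qquad V_0=\lambda\zeta+d\,\zeta*K,\qquad
d=\frac{3\gamma\lambda}{4\pi},
\end{equation}
where $\lambda>0$ and $v\ge0$ is any bounded even function of compact
support. Since $K$ is harmonic away from the origin, $V=dK$ outside a ball.
For example, every bounded even $V$ that equals $dK$ for $|x|>1$ and exceeds
a large multiple of $d>0$ for $|x|\le1$ has this form.

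On the torus of side $L$ we identify a function $h$ with
$L^{-3}\sum_k\wh h(k)e^{ikx}$, where $k\in(2\pi/L)\mathbb Z^3$. The
Hamiltonian is
$$
H=-\sum_{i=1}^N\Delta_i+\sum_{i<j}V(x_i-x_j).
$$
Another choice of $\Omega(0)$ would only add a constant to $H$. Let
$e(\varrho)$ be any limit point of the bosonic ground state energy per
particle as $N,L\to\infty$ with $N/L^3=\varrho$. Let $f$ be the solution of
$-2\Delta f+Vf=0$ that tends to $1$ at infinity (see Lemma \ref{scat}), and
define
$$
8\pi a=\lim_{R\to\infty}\int_{|x|<R}Vf,\qquad \edd=\frac d{6a},\qquad
g(k)=8\pi a\big(1+\edd\Omega(k)\big).
$$

From now on we measure lengths in units of $n=\varrho^{-1/2}$. The density
becomes $n$ and the potential becomes $V_n(x)=n^2V(nx)$. We write $E$ for
the ground state energy in these units. The limit $L\to\infty$ is always
taken first, and errors that vanish in this limit are omitted. We abbreviate
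$\int_k=(2\pi)^{-3}\int dk$, $\la x\ra=(1+|x|^2)^{1/2}$ and
$(h_1,h_2)=\int h_1h_2$.

Fix a smooth radial $0\le\chi\le1$ with $\chi=1$ for $|x|\le1/2$ and
$\chi=0$ for $|x|\ge1$. We use two short lengths,
$$
b=n^{-\delta},\qquad b_1=b^{7/4},
$$
where $\delta>0$ is a small absolute constant. We write $O_b(n^\alpha)$ for
a quantity bounded by a constant times $b^{-p}n^\alpha$, with an absolute
exponent $p$ independent of $\delta$. Finitely many $p$ occur, so we can fix
$\delta$ such that each $O_b(n^{-1/10})$ tends to zero. We also fix a
momentum $0<k_0<1$, which is sent to zero after $n\to\infty$. Constants may
depend on $V$ and $k_0$, except that those in $O(k_0)$ do not depend on
$k_0$.

We remove the discontinuity of $\wh V_n$ at the origin in two ways. With
$\Omega_-=-1$ and $\Omega_+=2$ let
$$
\wh V_n^\pm(k)=\wh V_n(k)+\frac{4\pi d}{3n}\big(\Omega_\pm-\Omega(k)\big)
\wh\zeta(k/n)\chi(k/k_0).
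$$
The potentials $V_n^\pm$ decay rapidly. Let $H^\pm$ and $E^\pm$ be the
corresponding Hamiltonians and energies. If $\wh h\ge0$, then
$2\sum_{i<j}h(x_i-x_j)\ge N^2L^{-3}\wh h(0)-Nh(0)$. Applying this to
$h=\pm(V_n^\pm-V_n)$ gives
\begin{equation}\label{sandwich}
\frac{E^-}{L^3}-\frac{2\pi d}3\Omega_-n-O(k_0)\le\frac E{L^3}\le
\frac{E^+}{L^3}-\frac{2\pi d}3\Omega_+n+O(k_0).
\end{equation}

\section{The trial state}

Correlations on distances below $b$ are described by $u$, and $U$ is the
potential that remains:
$$
u(x)=-\chi(x/b)\log f(nx),\qquad
U=n\big(V_n+2\Delta u-2|\nabla u|^2\big),\qquad U^\pm=U+n(V_n^\pm-V_n).
$$
The pairs are described by a function $\phi$. We call $\phi$
\emph{admissible} if $\wh\phi$ is real, even and supported in
$|k|\le b_1^{-1}$, and if, with constants independent of $n$,
\begin{equation}\label{adm}
\wh\phi\ge-C_1b^2,\qquad
|\partial^j\wh\phi(k)|\le C_j'\la k\ra^{-2-|j|}\la bk\ra^{-8}
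\quad\text{for all }j .
\end{equation}
Then $\phi=\kappa_+*\kappa_+-\kappa_-*\kappa_-$, where
$$
\wh\kappa_+=(\wh\phi+2C_1b^2)^{1/2}\chi(b_1k/2),\qquad
\wh\kappa_-=(2C_1)^{1/2}\,b\,\chi(b_1k/2).
$$
Let $G$ be the convex function with $G(0)=0$ whose derivative $G'(t)$ is $t$
truncated at $\pm n^{9/10}$. Write $\sigma=\sum_i\delta_{x_i}$ and
$u_{ij}=u(x_i-x_j)$. Given a number $\bar n$ with $|\bar n-n|\le n^{2/3}$,
put $\tilde\sigma=\sigma-\bar n$, $\xi_\pm=\kappa_\pm*\tilde\sigma$ and
$z=\bar n\exp(2\bar n\int u)$. The trial state is the normalized vector in
Fock space with components
\begin{equation}\label{state}
\Psi_N={\rm const}\ \frac{z^{N/2}}{\sqrt{N!}}
\exp\Big(-\sum_{i<j}u_{ij}-\frac1n\int\big[G(\xi_+)-G(\xi_-)\big]\Big).
\end{equation}
Without the truncation, the last term in the exponent would be the pair term
$-(\tilde\sigma,\phi*\tilde\sigma)/2n$. We choose $\bar n$ in Section
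\ref{s:en} and $\phi$ in Section \ref{s:min}. This state has the correct
energy to second order.

\begin{theorem}\label{main}
For each $\gamma\in[0,1)$ and each $\zeta$ there is $\lambda_0>0$ such that
the following holds for every potential \eqref{V} with
$0<\lambda\le\lambda_0$. We have $a>0$ and $0\le\edd<1$, and as
$\varrho\to0$
$$
e(\varrho)=4\pi a\varrho\Big[1+\frac{128}{15\sqrt\pi}\,Q_5(\edd)
(\varrho a^3)^{1/2}+o(\varrho^{1/2})\Big].
$$
\end{theorem}

For $v=0$ one has $\edd=\gamma+O(\lambda)$, and $\edd$ decreases
continuously to zero as the height and range of $v$ grow. Hence all values
in $[0,1)$ are covered.

Put $\Gamma(y)=\frac12(\sqrt{1+y}-1-\frac y2+\frac{y^2}8)$, so that
$|\Gamma(y)|\le C\min(y^2,|y|^3)$ for $y\ge-1$. The radial integral
$\int_0^\infty t^4\,\Gamma(2g/t^2)dt=\frac{4\sqrt2}{15}g^{5/2}$ shows that
the theorem is equivalent to
\begin{equation}\label{goal}
\frac E{L^3}=4\pi an+\cQ+o(1),\qquad
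\cQ=\int_kk^2\,\Gamma(2g/k^2)=\frac{512\sqrt\pi}{15}a^{5/2}Q_5(\edd).
\end{equation}

\section{The scattering problem}

Let $w(x)=(a-d\,\Omega(x)/12)/|x|$, so that $\wh w=g/2k^2$.

\begin{lemma}\label{scat}
If $\lambda$ is small, depending only on $\gamma$ and $\zeta$, then $f$
exists, is even, and satisfies $0<c\le f<1$, $1-f\le C\la x\ra^{-1}$ and
$|\nabla f|\le C\la x\ra^{-2}$. For large $|x|$ and all $j$,
\begin{equation}\label{asy}
|\partial^j(1-f-w)|\le C_j|x|^{-3/2-|j|}.
\end{equation}
Moreover $a>d/6$, and hence $\inf g>0$.
\end{lemma}

\Proof We have $|V_0|\le C\lambda\la x\ra^{-3}$. Let $f(x)$ be the
expectation of $\exp(-\int_0^\infty V)$ along the Brownian motion with
generator $2\Delta$ started at $x$. Khasminskii's lemma \cite{Si} and
Jensen's inequality give $c\le f\le2$. This function is decreasing in $v$
and solves $1-f=(8\pi|x|)^{-1}*(Vf)$. Therefore
$|1-f|\le C\la x\ra^{-3/4}$, and $q=Vf-V_0$ is $O(\la x\ra^{-15/4})$. Now
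$$
1-f=\zeta*\frac{\lambda(1-\gamma\Omega/2)}{8\pi|x|}+\frac1{8\pi|x|}*q,
\qquad 8\pi a=\lambda+\int q .
$$
This gives \eqref{asy} for $j=0$. The bounds on derivatives follow from
interior elliptic estimates on dyadic annuli, since
$2\Delta(1-f-w)=dK(1-f)$ outside a ball.

If $v=0$, the bound on $q$ carries a factor $\lambda^2$. The first term
then dominates, so $1-f\ge c\la x\ra^{-1}$. By monotonicity this holds for
all $v$. Along the $x_3$-axis it yields $a>d/6$. \QED

\begin{lemma}\label{lemU}
Let $s=\chi(x/b)w$ and $U_1=-2\Delta(w-s)$. Then $|\wh s|\le Cb^2$,
$\wh U_1=g-2k^2\wh s$ and $n\wh u-\wh s=O_b(n^{-1/2})$. For $k\neq0$ and all
$j,p$,
\begin{equation}\label{Ub}
|\partial^j\wh U|\le C_{j,p}|k|^{-|j|}\la bk\ra^{-p},\qquad
\wh U-\wh U_1=O_b(n^{-1/2})\la bk\ra^{-p}.
\end{equation}
Furthermore
\begin{equation}\label{U0}
\frac n2\wh U(0)+\cB=4\pi an+\cQ+o(1),\qquad\text{where}\quad
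\cB=\cQ-\int_k\Big(\frac{\wh U_1^2}{4k^2}+\wh U_1\wh s\Big)=O(b^{-1}).
\end{equation}
\end{lemma}

\Proof Put $u_0=-\log f(n\,\cdot)$. By Lemma \ref{scat},
$|nu_0-w|\le Cn^{-1/2}|x|^{-3/2}$, and the first assertions follow. The
scattering equation gives
$$
U=-2n\Delta(u_0-u)+2n\big(|\nabla u_0|^2-|\nabla u|^2\big).
$$
Both $U$ and $U_1$ vanish for $|x|\le b/2$ and equal $dK$ for $|x|\ge b$.
By \eqref{asy}, $|\partial^j(U-U_1)|\le C_jn^{-1/2}b^{-7/2-|j|}$. The
function $b^3U_1(bx)$ is independent of $b$ and differs from $d\,\zeta*K$ by
a test function. This proves \eqref{Ub}.

By the divergence theorem, $\wh U_1(0)=8\pi a$ and
$\int\Delta\big(n(u_0-u)-(w-s)\big)=0$. Hence
$$
\frac n2\wh U(0)=4\pi an+\int\big(|\nabla w|^2-|\nabla s|^2\big)
+O_b(n^{-1/2}).
$$
Inserting $\wh w=\wh s+\wh U_1/2k^2$ gives \eqref{U0}. \QED

In particular $\wh U^\pm(k)\ge c-Cb^2k^2$. We also record that
\begin{equation}\label{ubar}
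0\le u\le C\bar u,\qquad|\nabla u|\le Cn\bar u^2,\qquad\text{where}\quad
\bar u(x)=\frac{e^{-|x|/b}}{1+n|x|}.
\end{equation}

\section{Computation of the energy}\label{s:en}

Let $\Psi$ be a real, normalized, translation invariant state. We write $\E$
for the expectation with respect to $\Psi^2$, and $\Ev=L^{-3}\E$. For a
vector field $Y=(Y_i)$ on configuration space let
$\|Y\|^2=\Ev\sum_i|Y_i|^2$ and $\dv Y=\sum_i\nabla_i\cdot Y_i$. Define
$$
F_i=-\sum_{j\ne i}\nabla u_{ij},\qquad
\cD=L^{-3}\sum_i\int|(\nabla_i-F_i)\Psi|^2,
$$
where $\nabla u_{ij}=(\nabla u)(x_i-x_j)$. Expanding this square gives
\begin{equation}\label{square}
L^{-3}\la\Psi,H^\pm\Psi\ra=\cD+\frac1n\Ev\sum_{i<j}U^\pm(x_i-x_j)-\Ev A_0,
\qquad A_0={\sum_{i,j,l}}'\nabla u_{ij}\cdot\nabla u_{il}.
\end{equation}
A prime means that all indices are distinct. Integration by parts and the
Schwarz inequality give, for every $Y$,
\begin{equation}\label{ibp}
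\big|\Ev(\dv Y+2Y\cdot F)\big|\le2\|Y\|\,\cD^{1/2}.
\end{equation}

We say that $\Psi$ satisfies the \emph{Ruelle bound} if
\begin{equation}\label{R}
\E{\sum_{i_1,\dots,i_m}}'\ \prod_{j=1}^m1(x_{i_j}\in P_j)
\le Cn^{m+\epsilon}\prod_{j=1}^m|P_j|
\end{equation}
for all $m\le m_1$ and all cubes $P_j$ of side $1/n$. We write
$A\lesssim B$ if $A\le Cn^{C'\epsilon}B$, with $C'$ depending only on
$\delta$. We fix $\epsilon>0$ so small that all factors $n^{C'\epsilon}$
below are at most $b^{-1/100}$. Then we fix $m_1$ large, depending on
$\delta$ and $\epsilon$.

Taking absolute values in $A_0$ gives only $nb^2$. The next lemma finds the
cancellation.

\begin{lemma}\label{three}
If $\Psi$ satisfies \eqref{R}, then
$|\Ev A_0|\lesssim b^{4/3}(\cD+b^{-1})$.
\end{lemma}

\Proof Consider a primed sum over the vertices of a connected graph whose
edges carry $u$ or $\nabla u$. The function $\bar u$ varies slowly on the
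scale $1/n$. By \eqref{ubar} and \eqref{R}, we may therefore replace each
sum by $n$ times an integral. We integrate over the edge vectors of a
spanning tree. The bound for $\Ev$ is then $n$ times the following factors:
\begin{itemize}
\item $b^2$ for a tree edge $u$, $b$ for a tree edge $\nabla u$, and $1$ for
a doubled tree edge $|\nabla u|^2$;
\item $(nb)^{-1}$ for one edge $u$ outside the tree, provided that the tree
path between its endpoints contains an edge that is not doubled.
\end{itemize}
The second rule follows from H\"older's inequality in the variable of that
tree edge, because $\int\bar u^2\le Cbn^{-2}$ and
$n\int\bar u^3\lesssim n^{-2}$. All further edges $u$ are bounded by a
constant.

Now define the chains
$$
Y^{(q)}_{i_0}={\sum}'u_{i_0i_1}\cdots u_{i_{q-1}i_q}\nabla u_{i_qj},\qquad
A_q={\sum}'u_{i_0i_1}\cdots u_{i_{q-1}i_q}\,
\nabla u_{i_0l}\cdot\nabla u_{i_qj}.
$$
Then $\dv Y^{(q+1)}=-A_q$. Up to terms with coinciding indices, we also have
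$Y^{(q+1)}\cdot F=-A_{q+1}$ and $|Y^{(q+1)}|^2=A_{2q+2}$. In each such term
we choose a tree that contains both gradient edges, doubled if they join the
same pair. An edge $u$ is left over, and it is not parallel to a doubled
edge. A term with $p$ vertices is therefore $\lesssim b^{2p-5}$, and always
$p\ge q+3$.

The terms of $|Y^{(1)}|^2$ with $p=3$ need a better bound. They add up to
$\frac12\sum'(u_{li}-u_{lj})^2|\nabla u_{ij}|^2$. On their support,
\eqref{ubar} implies
$|u_{li}-u_{lj}|\le Cn|x_i-x_j|\bar u_{li}\bar u_{lj}$. The summand is thus
at most $Cn^2\bar u_{li}^2\bar u_{lj}^2\bar u_{ij}^2$, and the contribution
is $\lesssim n^{-1}$.

With $\alpha_q=|\Ev A_q|$, inequality \eqref{ibp} now gives
$$
\alpha_q\lesssim\alpha_{q+1}+b^{2q+1}
+\big(\alpha_{2q+2}+b^{\max(3,2q+1)}\big)^{1/2}\cD^{1/2}.
$$
We claim that $\alpha_q\lesssim b^{2(q+2)/3}(\cD+b^{-1})$. For
$1/\delta\le q\le2/\delta+2$ this follows from the direct bound
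$\alpha_q\lesssim nb^{2q+2}$. For smaller $q$ it follows by downward
induction, because $\max(3,2q+1)\ge\frac43(q+2)-1$. \QED

\begin{lemma}\label{energy}
Let $\phi$ be admissible. One can choose $\bar n$ so that the state
\eqref{state} has density $n-1/n$. Its $m$-point densities are at most
$(2n)^m$, and
\begin{equation}\label{EM}
L^{-3}\la\Psi,H^+\Psi\ra\le\frac n2\wh U^+(0)
+\int_k\frac{k^2\wh\phi^{\,2}-\wh U^+(\wh\phi+\wh s)}{1+2\wh\phi+2\wh s}
+o(1).
\end{equation}
\end{lemma}

\Proof {\it Step 1. Adding a particle.} Put $h_\pm=G'(\xi_\pm)$ and
$\Pi=\kappa_+*h_+-\kappa_-*h_-$, so that $\Pi=O_b(n^{9/10})$. Let
$\nu(x)=(N+1)\Psi_{N+1}^2(\sigma+\delta_x)/\Psi_N^2(\sigma)$. Since
$0\le G''\le1$,
\begin{equation}\label{nu}
\nu=\bar n\exp\big(-2u*\tilde\sigma-2\Pi/n+O_b(n^{-1})\big).
\end{equation}
As $u\ge0$, we have $u*\tilde\sigma\ge-Cb^2$ and so $\nu\le2n$. This bounds
the $m$-point densities.

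Let $I(\varphi)=(\varphi,\sigma-\nu)$ and
$D_xA=A(\sigma+\delta_x)-A(\sigma)$. The definition of $\nu$ implies the
identity of \cite{NZ},
\begin{equation}\label{gnz}
\E[I(\varphi)A]=\E\int\varphi(x)\nu(x)D_xA\,dx .
\end{equation}
We have $|D_x\nu(y)|\le t(x-y)$, where
$t=Cnu+C\sum_\pm|\kappa_\pm|*|\kappa_\pm|$ has integral $O_b(1)$. Hence
$|D_xI(\varphi)|\le(|\varphi|+t*|\varphi|)(x)$. Using \eqref{gnz} with
$A=I(\varphi)$ and $A=I(\varphi)^3$, we obtain
\begin{equation}\label{noise}
\big(\E I(\varphi)^4\big)^{1/4}
\le O_b(1)\big(n^{1/2}\|\varphi\|_2+n^{1/4}\|\varphi\|_4\big).
\end{equation}
The right side is $O_b(n^{1/2})$ for $\varphi=\kappa_\pm$ and for
$\varphi=nu$.

{\it Step 2. Fourth moments.} Let $\tilde\nu=\nu-\bar n$. Denote by
$\|\cdot\|_*$ and $(\cdot,\cdot)_*$ the norm and scalar product of $L^2$
with the periodized weight $\la x/\ell\ra^{-4}$. We take $\ell=O_b(1)$ so
large that, for all $h$ and $h'$,
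$$
|(h,\kappa_+*h')_*-(\kappa_+*h,h')_*|\le\tfrac14\|h\|_*\|h'\|_* .
$$
Let $\mathcal N$ stand for random variables with
$(\E\mathcal N^4)^{1/4}=O_b(n^{1/2})$. Write
$\tilde\sigma=\tilde\nu+(\sigma-\nu)$. The convolutions with $nu$ and
$\kappa_-$ have norms $O(b^2)$ and $O(b)$. By \eqref{noise},
$$
\|nu*\tilde\sigma\|_*+\|\kappa_-*h_-\|_*\le Cb^2\|\tilde\nu\|_*+\mathcal N .
$$
By \eqref{nu},
$|\tilde\nu+2\Pi|\le Cn|u*\tilde\sigma|+o(1)|\Pi|+O_b(1)$. Together these
give
$\|\kappa_+*h_++\tilde\nu/2\|_*\le o(1)\|\tilde\nu\|_*+\mathcal N$.
Since $h_+^2\le h_+\xi_+$, it follows that
$$
\|h_+\|_*^2\le(h_+,\kappa_+*\tilde\nu)_*+\mathcal N\|h_+\|_*
\le-\tfrac13\|\tilde\nu\|_*^2+\tfrac14\|h_+\|_*\|\tilde\nu\|_*
+\mathcal N\big(\|h_+\|_*+\|\tilde\nu\|_*\big).
$$
Thus $\|\tilde\nu\|_*\le\mathcal N$. With \eqref{noise} and translation
invariance we conclude that
\begin{equation}\label{four}
\E|\varphi*\tilde\sigma(x)|^4=O_b(n^2)\qquad\text{if}\quad
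\|\la x\ra^2\varphi\|_2+n^{-1/4}\|\varphi\|_4=O_b(1).
\end{equation}
The density is $\E\nu=\bar n+O_b(n^{1/2})$ and depends continuously on
$\bar n$. Hence it takes the value $n-1/n$.

{\it Step 3. The energy.} We have $|h_\pm-\xi_\pm|\le n^{-9/10}\xi_\pm^2$.
By \eqref{four}, the field $\Pi-\phi*\tilde\sigma$ and its gradient are
$O_b(n^{1/10})$ in root mean square. Expanding \eqref{nu} now gives
$$
\tilde\nu=-2(nu+\phi)*\tilde\sigma+r,\qquad \E r^2=O_b(n^{1/3}).
$$
Let $\tilde\sigma_k$ and $r_k$ be the Fourier transforms of $\tilde\sigma$
and $r$. We apply \eqref{gnz} with $\varphi=e^{-ikx}$ and
$A=\tilde\sigma_{-k}$, and get
$$
(1+2n\wh u+2\wh\phi)\,\Ev|\tilde\sigma_k|^2=n-1/n+\Ev\tilde\sigma_{-k}r_k .
$$
Put $S=(1+2\wh\phi+2\wh s)^{-1}$. By the Schwarz inequality and
\eqref{four}, every $M$ with $|\wh M|\le C\la bk\ra^{-4}$ satisfies
\begin{equation}\label{cov}
n^{-1}\Ev(\tilde\sigma,M*\tilde\sigma)=\int_k\wh MS+O_b(n^{-1/3}).
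\end{equation}

For our state, $\cD=n^{-2}\Ev(\sigma,|\nabla\Pi|^2)$. The Fourier transform
of $|\nabla\Pi|^2$ is supported in $|k|\le4/b_1$. By \eqref{four} we may
therefore replace $\sigma$ by $n$, with an error $O_b(n^{-1/3})$. Then
\eqref{cov} gives $\cD=\int_kk^2\wh\phi^{\,2}S+o(1)\le C/b$. Lemma
\ref{three} shows that $\Ev A_0=o(1)$.

Finally, $\wh U^+(0)>0$ and $2\bar n(n-1/n)-\bar n^2\le n^2$. So
\eqref{cov} also gives
$$
\frac1n\Ev\sum_{i<j}U^+(x_i-x_j)\le\frac n2\wh U^+(0)
+\frac12\int_k\wh U^+(S-1)+o(1).
$$
Inserting these estimates in \eqref{square} proves \eqref{EM}. \QED

\section{The minimization}\label{s:min}

Without the small term $\wh s$, the integrand in \eqref{EM} is the function
minimized in \cite{ESY}. Their variable $e_p$ is our $-\wh\phi$, and their
term $\wh f_p$, which causes the factor $1+O(h)$, is absent. We take the same
minimizer, with cutoffs:
\begin{equation}\label{phi}
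\wh\phi=\tfrac12\big(\sqrt{1+y}-1\big),\qquad y=\frac{2\wh U^\circ}{k^2},
\qquad\wh U^\circ=\big(1-\chi(k/2k_0)\big)\chi(b_1k)\,\wh U .
\end{equation}
By Lemma \ref{lemU}, $y\ge-Cb^2$ and $\phi$ is admissible. The part of
$\wh U$ removed by $\chi(b_1k)$ is smaller than every power of $1/n$.

\begin{lemma}\label{upper}
$E^+/L^3\le\frac n2\wh U^+(0)+\cB+O(k_0)+o(1)$.
\end{lemma}

\Proof The region $|k|\le2k_0$ contributes $O(k_0)$ both to \eqref{EM} and
to $\cB$. Outside it we may replace $\wh U^+$ by
$\wh U^\circ=2k^2\wh\phi(1+\wh\phi)$. The integrand becomes
$$
-k^2\wh\phi^{\,2}-\wh U^\circ\wh s
+2\wh s\,\frac{k^2\wh\phi^{\,2}+\wh U^\circ(\wh\phi+\wh s)}
{1+2\wh\phi+2\wh s}.
$$
The last term has integral $O(b)$. The first equals
$k^2\Gamma(y)-(\wh U^\circ)^2/4k^2$. By \eqref{Ub} and dominated
convergence, the integral in \eqref{EM} is $\cB+O(k_0)+o(1)$.

It remains to fix the particle number, which we do by the usual gluing.
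Keep $n$ fixed and take the trial state on a torus of side $L_0$. Localize
it with a smooth function that is supported in the fundamental cube and
equals one outside a boundary layer of unit width. Then fill a much larger
torus with independent copies. The potential $V_n^+$ is integrable and the
densities are bounded. Hence the energy and the mean particle number per
copy change by $o(L_0^3)$.

By the law of large numbers, the total particle number $N'$ is less than
$nL^3$ with probability tending to one. The other sectors are negligible,
because $H^+\ge-C(n)N'$. Adding a particle with constant wave function costs
at most $n\wh V_n^+(0)\le C$. No symmetrization is needed here, since the
bosonic ground state energy is the unrestricted one. The missing density is
$1/n$, so the cost per volume is $O(1/n)$. Now let $L_0\to\infty$. \QED

\section{A priori bounds}

Put $\mu=\wh U^-(0)$ and let $\cE$ be the ground state energy of
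$H^--\mu N$ in Fock space. It is attained, since $V_n^-$ dominates a
potential of positive type with positive integral. From now on $\Psi$ is the
positive ground state in a minimizing sector. It is translation invariant.

Let $\omega$ be the periodization of $\frac14\la k_0x/\ell_0\ra^{-4}$, and
put $\omega_i=\omega(x_i)$, $N_\omega=\sum_i\omega_i$ and
$T_\omega=-\sum_i\nabla_i\cdot\omega_i\nabla_i$.

\begin{lemma}\label{stable}
If $\ell_0$ is large and $\lambda$ is small, depending only on $\gamma$ and
$\zeta$, then
$$
H^--\mu N-\cE\ge\tfrac12T_\omega+N_\omega-Cn .
$$
\end{lemma}

\Proof Localize an arbitrary state with $\sqrt{1-\omega}$, that is, discard
the $i$-th particle with probability $\omega_i$. The localized state has
energy at least $\cE$. Subtracting the two energies gives
\begin{equation}\label{loc}
H^--\mu N-\cE\ge T_\omega
+\sum_{i<j}\big[1-(1-\omega_i)(1-\omega_j)\big]V_n^-(x_i-x_j)-CN_\omega .
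\end{equation}
We drop $v\ge0$ and return to the original units until \eqref{st}. Up to
that point, constants depend only on $\gamma$ and $\zeta$. What remains of
the potential is $\lambda v^-$, where $\wh{v^-}$ is smooth and
$$
(1-\gamma)\wh\zeta\le\wh{v^-}\le3\wh\zeta,\qquad
|\nabla^jv^-|\le C\la x\ra^{-3-j}\la k_0x/n\ra^{-20}\quad(j=0,1).
$$
The second bound follows from a dyadic decomposition in $k$. Write
$1-\omega=\cos\alpha$. The pair potential in \eqref{loc} is then
$\lambda\sV$, with
$$
\sV(x,y)=\big[\sin\alpha(x)\sin\alpha(y)+1-\cos(\alpha(x)-\alpha(y))\big]
v^-(x-y).
$$
It satisfies $|\nabla_x^j\sV|\le C\omega(x)\la x-y\ra^{-3-j}$ for $j=0,1$.

Tile the torus by \emph{large} cubes of side $R\in[n/2,n]$. Halve them
repeatedly down to \emph{small} cubes $P$ with side in $[1/2,1]$. For a cube
$Q$, let $\omega_Q$ be the value of $\omega$ at its center and $N_Q$ the
number of particles in it. For a positive measure $\tau$ put
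$I=\sum_P\omega_P\tau(P)^2$. Then
\begin{equation}\label{pos}
(\tau,\sV\tau)\ge cI,\qquad
\sum_P\omega_P^{-1}\sup_P|\sV\tau|^2\le CI .
\end{equation}
For the kernel $\sin\alpha(x)\,v^-(x-y)\sin\alpha(y)$ this follows from the
bounds on $\wh{v^-}$, because $\zeta\ge0$ and $\zeta(0)>0$. The rest of
$\sV$ is at most $\sqrt{\omega(x)\omega(y)}$ times a slowly varying function
of $x-y$ with integral $O(\ell_0^{-2})$. It is a small perturbation.

Given a configuration, start from the large cubes. Subdivide a cube whenever
it is not small and contains more than $m_0$ particles. Let $Q_i$ be the
final cube that contains $x_i$. The sets $\prod_iQ_i$ partition
configuration space, and we impose Neumann conditions on each. Let $\E_i$ be
the average over $x_i\in Q_i$, except that $\E_i$ is the identity if $Q_i$
is small. Put $\tau_i=\E_i\delta_{x_i}$ and $\tau=\sum_i\tau_i$. Order the
particles by increasing $|Q_i|$. Then
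\begin{equation}\label{tele}
\sum_{i<j}\sV(x_i,x_j)=\sum_{i<j}(\tau_i,\sV\tau_j)
+\sum_i(1-\E_i)\big(\sV\tau+\sV\tau_i'\big)(x_i),\qquad
\tau_i'=\sum_{j>i}\delta_{x_j}-\sum_{j\ge i}\tau_j .
\end{equation}

By \eqref{pos}, the first sum is at least $cI-C\sum_Q\omega_QN_Q/|Q|$, where
$Q$ runs over the final cubes. Consider those $Q$ that are not large. By a
geometric series, the sum of $\omega_Q/|Q|$ over them is at most $C$ times
the same sum over the minimal subdivided cubes. The latter are disjoint and
each contains more than $m_0$ particles, so this sum is at most $CI/m_0^2$.
The Schwarz inequality gives
$$
\sum_Q\omega_QN_Q/|Q|\le CI/m_0+CR^{-3}N_\omega .
$$
We fix $m_0$ large enough to absorb the first term on the right.

Next take a cube $Q=Q_i$ of side $r$ that is not small, and freeze the other
particles. For $\psi\in H^1(Q)$, split off the mean of $\psi$ and apply
Sobolev's inequality to the rest. This bounds
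$|\int_Q|\psi|^2(1-\E_i)\Phi|$ by each of
$$
C|Q|^{-1/2}\|\Phi\|_{6/5}\|\psi\|\|\nabla\psi\|
+C\|\Phi\|_{3/2}\|\nabla\psi\|^2,\qquad
C\Big(\sum_{P\subset Q}\sup_P|\Phi|^2\Big)^{1/2}\|\psi\|\|\nabla\psi\| .
$$
We use the second bound for $\Phi=\sV\tau$ and the first for
$\Phi=\sV\tau_i'$. The measure $\tau_i'$ has total variation at most $2m_0$
on each dyadic cube of side $r$. Its part in $Q$ and the adjacent cubes
contributes at most $C\omega_Q$ to both norms in the first bound. Its
remaining part produces an oscillation of at most $C\omega_Qr^{-3}$ on $Q$,
and constants do not matter. For small $\lambda$ we find
$$
-\tfrac12\nabla_i\cdot\omega_i\nabla_i+\lambda(1-\E_i)(\sV\tau+\sV\tau_i')
\ge-C\lambda^2\Big(\frac{\omega_Q}{|Q|}
+\sum_{P\subset Q}\omega_P^{-1}\sup_P|\sV\tau|^2\Big).
$$
By \eqref{pos}, the sum of the right side over $i$ is at least
$-C\lambda^2I$. Hence, for small $\lambda$,
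\begin{equation}\label{st}
\tfrac12T_\omega+\lambda\sum_{i<j}\sV(x_i,x_j)\ge
c\lambda R^{-3}\sum_{Q\ \rm large}\omega_QN_Q^2-C\lambda R^{-3}N_\omega .
\end{equation}
After rescaling, $R^{-3}$ becomes a factor of order $1/n$. We insert
\eqref{st} in \eqref{loc}, minimize over each $N_Q$, and use
$\sum_Q\omega_Q\le C$. \QED

\begin{lemma}\label{ruelle}
If $\lambda$ is small, depending only on $\gamma$, $\zeta$, $\epsilon$ and
$m_1$, then $\Psi$ satisfies \eqref{R}.
\end{lemma}

\Proof {\it Step 1. Clusters.} Let
$\mathcal Z=N_\omega+\sum_{|x_j|\le1}|x_j|^{-2}$. Lemma \ref{stable} and
Hardy's inequality give $H^--\mu N-\cE\ge2\alpha^2\mathcal Z-Cn$ with an
absolute $\alpha>0$. Suppose that
$|\nabla\varphi|^2\le\omega+|x|^{-2}1(|x|\le1)$, and let
$\Phi=\exp(\alpha\sum_j\varphi(x_j))$. The eigenvalue equation gives
$$
\la\Phi\Psi,(H^--\mu N-\cE)\Phi\Psi\ra=\E|\nabla\Phi|^2
\le\alpha^2\E[\Phi^2\mathcal Z].
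$$
Thus $\E[\Phi^2(\mathcal Z-C_2n)]\le0$ for some $C_2$, and therefore
$\E\Phi^2\le2\sup\{\Phi^2:\mathcal Z\le2C_2n\}$.

Let $N_r$ be the number of particles in a ball of radius $r$. We make three
choices of $\varphi$:
\begin{itemize}
\item $\varphi=\omega$ gives $\E e^{2\alpha N_\omega}\le2e^{Cn}$;
\item $\varphi=\min(1,\log_+(er/|x|))$ gives
$\E e^{2\alpha N_r}\le2e^{Cnr^2}$ for $r\le1/3$;
\item $\varphi=\min(\frac1{20}\log n,\log_+(n^{-11/20}/|x|))$ gives
$\E n^{\alpha N_r/10}\le2$ for $r=n^{-3/5}$.
\end{itemize}
In the last case we used that $\Phi=1$ when $\mathcal Z\le2C_2n$.

Fix $\mathbf y=(y_1,\dots,y_m)$. Call a configuration \emph{good} if the
following bounds hold for all centers within distance $2$ of some $y_i$:
$$
N_\omega\le Cn,\qquad N_r\le C(\log^2n+nr^2)\ \text{ for }r\le1,\qquad
N_r\le m_2\ \text{ for }r=\tfrac12n^{-3/5}.
$$
By a union bound over a net of centers and dyadic radii, the complement has
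probability at most $Cn^{3-\alpha m_2/10}$. We fix $m_2$ large, depending
only on $m$.

For a good configuration $\sigma$, let $W_\sigma$ be the negative part of
$V_n^-$ convolved with $\sigma$. Particles at distance more than $1$
contribute at most a constant. Each of the others contributes at most
$C\lambda n^2\la n(x-x_j)\ra^{-3}$. Put $r_1=n^{-\epsilon/6m}$. Summing over
dyadic shells, this second part $W'$ satisfies, near each $y_i$,
$$
\sup_x\int_{|x-x'|\le r_1}\frac{W'(x')}{|x-x'|}dx'
\le C_3\lambda m_2+C\big(n^{-2/5}+r_1\big)\log^3n .
$$
Here $C_3$ depends only on $\gamma$ and $\zeta$. The form bound for Kato
potentials \cite{Si} then gives
$W_\sigma\le C_3'\lambda m_2(-\Delta+r_1^{-2})+C$ on functions supported in
the unit ball around $y_i$. The constant $C_3'$ is of the same kind as $C_3$.

{\it Step 2. Tagged particles.} Let $\mathbf x=(x_1,\dots,x_m)$, let
$\sigma$ be the configuration of the other particles, and put
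$\psi=(N!/(N-m)!)^{1/2}\Psi$. Define
$$
t=(|\mathbf x-\mathbf y|^2+n^{-2})^{1/2},\qquad
\beta=3m-2-\epsilon/2,\qquad W=\chi(|\mathbf x-\mathbf y|)^2\,t^{-\beta}.
$$
The other particles have energy at least $\cE$. Multiplying the eigenvalue
equation by $W\psi$ therefore gives
$$
\int W|\nabla_{\mathbf x}\psi|^2-\frac12\int(\Delta W)\psi^2\le
\int W\Big(\sum_iW_\sigma(x_i)-\sum_{i<j\le m}V_n^-(x_i-x_j)+m\mu\Big)\psi^2 .
$$
The $\sigma$ that are not good contribute $O(1)$ to the right side, by Step 1
and the Schwarz inequality. For good $\sigma$ we apply the form bound to
$\sqrt W\psi$, and Hardy's inequality to the tagged pairs. Note that
$$
-\Delta t^{-\beta}\ge\tfrac12\beta\epsilon\,t^{-\beta-2},\qquad
|\nabla t^{-\beta/2}|^2\le\beta^2t^{-\beta-2}.
$$
For small $\lambda$ the gradient terms are thus absorbed by the left side.
Derivatives of $\chi$ cost $Cn^m$, because
$\int_{|\mathbf x-\mathbf y|\le1}\psi^2\le Cn^m$ by Step 1. We obtain
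$$
\int Wt^{-2}\psi^2\le Cr_1^{-2}\int W\psi^2+Cn^m .
$$
The region $t\le cr_1$ on the right can be absorbed as well. Hence
$\int Wt^{-2}\psi^2\le Cr_1^{-3m}n^m=Cn^{m+\epsilon/2}$. Restricting the
integral to $t\le C/n$ gives \eqref{R}. \QED

This fixes $\lambda_0$. It does not depend on $v$ or $k_0$.

\section{The lower bound}

Call a point $x$ \emph{regular} if every ball of radius $r>0$ with center
within distance $3$ of $x$ contains at most $n^{2\epsilon}(1+nr^3)(1+r)$
particles. By \eqref{R} and Markov's inequality, a given point is irregular
with probability at most $Cn^{4-2\epsilon m_1}$. All quantities below are
integrals of stationary fields whose second moments are bounded by a power of
$n$ depending only on $\delta$. For large $m_1$ the irregular points
therefore contribute $O(n^{-10})$, and we estimate as if all points were
regular.

Call a pair \emph{close} if its distance is at most $n^{-2/3}$. Summing over
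dyadic shells gives
\begin{equation}\label{rows}
\sum_j\bar u_{ij}\lesssim1,\qquad
\sum_{j\ \rm not\ close}\bar u_{ij}\lesssim b^2,\qquad
\sum_{j\ \rm not\ close}\bar u_{ij}^2\lesssim n^{-2/3}.
\end{equation}
From \eqref{R} we also get
$\Ev\sum'_{\rm close}\bar u_{ij}\lesssim n^{-1/3}$.

Put $\eta=b_1^{-3}\zeta(\cdot/b_1)$, $\xi=\eta*\sigma-n$ and
$\theta=b^{5/4}$. Let $J(x)$ be a vector field that depends on the
configuration in a translation covariant way. We assume that
$|J|\lesssim b_1^{-1}$ near regular points, and that $X=\eta*J$ is locally
Lipschitz in the particle positions with polynomially bounded moments. Let
$\partial_i$ be the gradient with respect to $x_i$ through the configuration
only, and put
$$
R_q={\sum}'u_{i_0i_1}\cdots u_{i_{q-1}i_q}\,(\partial_{i_0}\cdot X)(x_{i_q}),
\qquad q_*=\lceil1/\delta\rceil .
$$

\begin{lemma}\label{test}
For such a field,
$$
\cD\ge\Ev\int\big[\nabla\xi\cdot J-(n+\xi+\theta n)|J|^2\big]
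-\sum_{q=0}^{q_*}(-2)^q\,\Ev R_q-o(1).
$$
\end{lemma}

\Proof We use chains that end in $X$:
$$
Z_{i_0}^{(q)}={\sum}'u_{i_0i_1}\cdots u_{i_{q-1}i_q}X(x_{i_q}),\qquad
A_q'={\sum}'u_{i_0i_1}\cdots u_{i_{q-1}i_q}\nabla u_{i_0l}\cdot X(x_{i_q}).
$$
We have $\dv Z^{(0)}=R_0-\int\nabla\xi\cdot J$, and
$\dv Z^{(q)}=R_q-A_{q-1}'$ for $q\ge1$. Also $Z^{(q)}\cdot F=\cL_q-A_q'$,
where $\cL_q$ collects the terms in which $l$ lies in the chain. For
$Z=\sum_{q\le q_*}(-2)^qZ^{(q)}$ the terms $A_q'$ telescope. Hence
\eqref{ibp} gives
$$
\cD\ge\Ev\Big[\int\nabla\xi\cdot J-\sum_q(-2)^q(R_q+2\cL_q)
+2(-2)^{q_*}A_{q_*}'\Big]-\|Z\|^2 .
$$

By the graph rules in the proof of Lemma \ref{three},
$\Ev|A_{q_*}'|\lesssim nb^{2q_*+1}/b_1$ and
$\Ev|\cL_q|\lesssim b^{2q-2}/b_1$. The first bound is $o(1)$, and so is the
second for $q\ge2$. Next, $\cL_0=0$, and by antisymmetry
$$
\cL_1=\tfrac12{\sum}'u_{ij}\nabla u_{ij}\cdot\big(X(x_i)-X(x_j)\big).
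$$
Each summand is at most $Cb_1^{-4}\bar u_{ij}^2\int_{|x-x_i|\le2b}|J|$. By
\eqref{rows} and the bound for close pairs,
$$
4\,\Ev|\cL_1|\le O_b(n^{1/3})\,\Ev\!\int|J|+O_b(n^{-1/3})
\le\frac{\theta n}2\,\Ev\!\int|J|^2+o(1).
$$

Jensen's inequality gives $\sum_i|X(x_i)|^2\le\int(n+\xi)|J|^2$. Let
$\mathsf u$ be the matrix $(u_{ij})_{i\ne j}$. For $q\ge1$, Schur's test
gives
$$
\sum_i|Z_i^{(q)}|^2\le\sum_{i,j}|X(x_i)|^2(\mathsf u^{2q})_{ij}.
$$
Walks that contain a close pair contribute $O_b(n^{-1/3})$ per volume. By
\eqref{rows}, the others contribute $\lesssim b^4n\,\Ev\!\int|J|^2$. Finally
we use $|Z|^2\le(1+b^2)|Z^{(0)}|^2+Cb^{-2}\sum_{q\ge1}|Z^{(q)}|^2$ and obtain
$\|Z\|^2\le\Ev\!\int(n+\xi+\theta n/2)|J|^2+o(1)$. \QED

\noindent{\bf Proof of Theorem \ref{main}.} We will show that
\begin{equation}\label{low}
\cE/L^3\ge-\mu n/2+\cB-O(k_0)-o(1).
\end{equation}
We may assume that $\cE/L^3\le-\mu n/2+\cB$. Define $\mathcal U$ by
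$\wh{\mathcal U}=\chi(b_1k)\wh U^-/\wh\eta^{\,2}$, noting that
$\wh\eta\ge1/2$ for $|k|\le1/b_1$. By \eqref{square} and Lemmas \ref{three}
and \ref{ruelle},
\begin{equation}\label{start}
\frac\cE{L^3}+\frac{\mu n}2\ge(1-\theta)\cD
+\frac1{2n}\Ev(\xi,\mathcal U*\xi)-\frac N{2nL^3}\int_k\wh U^--o(1).
\end{equation}

{\it Step 1. Fluctuations are small.} Apply Lemma \ref{test} with
$J=b\nabla\xi/n$. Since $n+\xi\lesssim n$ and $\partial_iX=O_b(n^{-1})$, we
get $\cD\ge\frac b{2n}\E|\nabla\xi|^2-O_b(1)$. Moreover
$\wh{\mathcal U}+bk^2/2\ge c$ for all $k$. Hence \eqref{start} implies
\begin{equation}\label{var}
\E\xi^2=O_b(n),\qquad N/(nL^3)=1+O_b(n^{-1/2}).
\end{equation}

{\it Step 2. The second square.} We define $\phi$ as in \eqref{phi}, but
with
$$
y=\frac{2\Theta\,\wh U^\circ}{k^2\wh\eta^{\,2}},\qquad
\Theta=\frac{1+2\theta}{1-\theta}.
$$
It is again admissible. Put $n_1=(1+2\theta)n$. The trial state suggests the
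field $J_0=-\nabla\phi*\xi/n_1$. We modify it where the density is large.
Let $B=(\xi-\theta n)_+$ and $M=n_1+B$, and set
$$
J=\frac{\nabla\xi}{2M}-\frac{\nabla\Xi}{2\sqrt{n_1M}},\qquad
\wh\Xi=\sqrt{1+y}\;\wh\xi-\frac{\wh B}{\sqrt{1+y}} .
$$
With $\wh\phi_1=\wh\phi/(1+2\wh\phi)$, this can be written as
\begin{equation}\label{J}
J=\frac{\nabla\xi}2\Big(\frac1M-\frac1{\sqrt{n_1M}}\Big)
+\nabla\sqrt{\frac M{n_1}}
-\frac{\nabla\phi*\xi+\nabla\phi_1*B}{\sqrt{n_1M}} .
\end{equation}
By \eqref{adm}, both $\nabla\phi$ and $\nabla\phi_1$ are bounded by
$C|x|^{-2}\la x\ra^{-20}$. Thus $|J|\lesssim b_1^{-1}$. In $X=\eta*J$ the
gradient of the second term can be moved onto $\eta$, so Lemma \ref{test}
applies.

We have $n+\xi+\theta n\le M\le n_1/b$. Also $M=n_1$ where $B=0$, and
$\nabla\xi=\nabla B$ where $B>0$. Hence
$$
\nabla\xi\cdot J-M|J|^2=\frac{|\nabla\xi|^2}{4M}-\frac{|\nabla\Xi|^2}{4n_1}
\ge\frac{|\nabla(\xi-B)|^2+b|\nabla B|^2-|\nabla\Xi|^2}{4n_1}.
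$$
In each Fourier mode, since $y\ge-Cb^2$,
$$
|\wh\xi-\wh B|^2+b|\wh B|^2-|\wh\Xi|^2+y|\wh\xi|^2
=\Big(b+\frac y{1+y}\Big)|\wh B|^2\ge0 .
$$
Our choice of $y$ ensures that $(1-\theta)k^2y/4n_1\le\wh{\mathcal U}/2n$.
So \eqref{start} and Lemma \ref{test} give
\begin{equation}\label{mid}
\frac\cE{L^3}+\frac{\mu n}2\ge-\frac12\int_k\wh U^-
-(1-\theta)\sum_{q=0}^{q_*}(-2)^q\,\Ev R_q-o(1).
\end{equation}

{\it Step 3. The terms $R_q$.} Differentiating \eqref{J} shows that
$$
\big|\partial_i\big(\eta*(J-J_0)\big)(x)\big|
\le O_b(n^{-1})\int\la x-x'\ra^{-4}\,1(B(x')>0)\,dx' .
$$
By \eqref{var}, the event $B(x')>0$ has probability $O_b(n^{-1})$. In view
of \eqref{rows}, we may therefore replace $J$ by $J_0$ in each $R_q$. Then
$$
(\partial_i\cdot X)(x)=\frac{\Upsilon(x-x_i)}{n_1},\qquad
\Upsilon=\Delta(\eta*\phi*\eta),\qquad|\nabla^j\Upsilon|\le Cb^{-3-j}
\quad(j\le2).
$$
Thus $\Ev R_0=(n/n_1)\Upsilon(0)+o(1)$. For $q\ge2$ we have
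$\Ev|R_q|\lesssim b^{2q-3}=o(1)$.

In $R_1=n_1^{-1}\sum'(u\Upsilon)(x_i-x_j)$ we replace $u\Upsilon$ by
$\eta*\eta*(u\Upsilon)$. The difference is supported in $|x|\le2b$ and is
bounded by $Cb^{-3}\bar u(x)\min(1,b_1^2/|x|^2)$. By \eqref{R} the error is
$\lesssim b_1^2b^{-3}=b^{1/2}$. Up to a negligible diagonal, the new sum is
a quadratic form in $n+\xi$. So \eqref{var} gives
$\Ev R_1=(n/n_1)\int s\Upsilon+o(1)$.

The right side of \eqref{mid} is therefore
$$
-\frac12\int_k\wh U^-
+\Theta^{-1}\int_kk^2\wh\eta^{\,2}\,\wh\phi\,(1-2\wh s)-o(1).
$$
We insert $\wh\phi=y/4-y^2/16+\Gamma(y)$. Up to an error $O(b)$, the two
integrals add up to
$$
\frac12\int_k(\wh U^\circ-\wh U^-)
-\int_k\Big(\frac{\Theta(\wh U^\circ)^2}{4k^2\wh\eta^{\,2}}
+\wh U^\circ\wh s\Big)
+\Theta^{-1}\int_kk^2\wh\eta^{\,2}\,\Gamma(y).
$$
The first term is $O(k_0)+o(1)$. In the second, replacing
$\Theta/\wh\eta^{\,2}$ by $1$ costs $O(\theta/b+b_1^2/b^3)=o(1)$, and
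replacing $\wh U^\circ$ by $\wh U_1$ costs $O(k_0)+o(1)$. The third tends to
$\cQ+O(k_0)$ by dominated convergence. This proves \eqref{low}.

Since $E^-\ge\cE+\mu nL^3$, we conclude that
$E^-/L^3\ge\frac n2\wh U^-(0)+\cB-O(k_0)-o(1)$. Now
$\wh U^\pm(0)=\wh U(0)+\frac{4\pi d}3\Omega_\pm$. Together with Lemma
\ref{upper}, \eqref{sandwich} and \eqref{U0}, this gives
$$
\big|E/L^3-4\pi an-\cQ\big|\le O(k_0)+o(1).
$$
Letting $n\to\infty$ and then $k_0\to0$ proves \eqref{goal}. \QED

\begin{thebibliography}{99}
\bibitem{A} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of
Second-Order Elliptic Equations}, Princeton Univ. Press, 1982.
\bibitem{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and
B. Schlein, arXiv:2603.13084 and arXiv:2609.25314.
\bibitem{BCS} G. Basti, S. Cenatiempo and B. Schlein, Forum Math. Sigma
{\bf 9}, e74 (2021).
\bibitem{BZ} N. N. Bogoliubov and D. N. Zubarev, Sov. Phys. JETP {\bf 1}, 83
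(1955).
\bibitem{BOSS} M. Brooks, J. Oldenburg, D. Saint Aubin and B. Schlein,
arXiv:2506.04153.
\bibitem{Rev} L. Chomaz et al., Rep. Prog. Phys. {\bf 86}, 026401 (2023).
\bibitem{D} F. J. Dyson, Phys. Rev. {\bf 106}, 20 (1957).
\bibitem{ESY} L. Erd\H os, B. Schlein and H.-T. Yau, Phys. Rev. A {\bf 78},
053627 (2008).
\bibitem{FS} S. Fournais and J. P. Solovej, Ann. of Math. {\bf 192}, 893
(2020); Invent. Math. {\bf 232}, 863 (2023).
\bibitem{NZ} H.-O. Georgii, Commun. Math. Phys. {\bf 48}, 31 (1976);
X. X. Nguyen and H. Zessin, Math. Nachr. {\bf 88}, 105 (1979).
\bibitem{Lee} J. O. Lee, J. Stat. Phys. {\bf 134}, 1 (2009).
\bibitem{LHY} T. D. Lee, K. Huang and C. N. Yang, Phys. Rev. {\bf 106}, 1135
(1957).
\bibitem{Lew} M. Lewin, J. Funct. Anal. {\bf 260}, 3535 (2011).
\bibitem{LY} E. H. Lieb and J. Yngvason, Phys. Rev. Lett. {\bf 80}, 2504
(1998).
\bibitem{LP} A. R. P. Lima and A. Pelster, Phys. Rev. A {\bf 84}, 041604(R)
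(2011); Phys. Rev. A {\bf 86}, 063609 (2012).
\bibitem{LS} D. Lundholm and J. P. Solovej, Commun. Math. Phys. {\bf 322},
883 (2013).
\bibitem{RT} L. Reichmann and A. Triay, arXiv:2607.00859.
\bibitem{R} D. Ruelle, Commun. Math. Phys. {\bf 18}, 127 (1970).
\bibitem{SUXF} R. Sch\"utzhold, M. Uhlmann, Y. Xu and U. R. Fischer, Int. J.
Mod. Phys. B {\bf 20}, 3555 (2006).
\bibitem{Si} B. Simon, Bull. Amer. Math. Soc. {\bf 7}, 447 (1982).
\bibitem{T} A. Triay, SIAM J. Math. Anal. {\bf 50}, 33 (2018).
\bibitem{YY} H.-T. Yau and J. Yin, J. Stat. Phys. {\bf 136}, 453 (2009).
\bibitem{Yin} J. Yin, Commun. Math. Phys. {\bf 295}, 1 (2010).
\end{thebibliography}

\end{document}
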